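# Skeleton-Stabilized Spline Approximation of Pollicott–Ruelle Resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze a Galerkin discretization of the Liouville equation for a smooth flow with a uniformly hyperbolic attractor. Densities are represented by maximally smooth splines of degree $k\ge1$ on a Cartesian mesh that is unrelated to the attractor, and the jumps of the $k$-th normal derivative are penalized with a fixed, arbitrary weight. No noise is added and no trajectories are integrated. We prove that, on every bounded region of the complex plane, the eigenvalues of the resulting sparse matrices converge to the Pollicott–Ruelle resonances, with the correct multiplicities and without spurious modes. Simple resonances and, for transitive attractors, averages with respect to the Sinai–Ruelle–Bowen measure converge with order $2k+1$, although the underlying eigenfunctions are in general singular distributions. The leading term of the eigenvalue error is identified. An exactly solvable example shows that the order is sharp and that the penalty cannot be omitted.

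## 1 Introduction

The long-time statistics of a chaotic flow are encoded in the spectrum of the operator that transports densities. For a uniformly hyperbolic attractor, time averages are given by the Sinai–Ruelle–Bowen (SRB) measure [3], and the frequencies and decay rates of correlations by the resonances of Pollicott and Ruelle [22, 23]. These resonances are eigenvalues of the generator of the flow on anisotropic spaces of distributions [5, 9, 13]. The idea of computing such spectral data from a finite matrix goes back to Ulam [26].

The difficulty is that the anisotropic spaces depend on the stable and unstable directions, which a general-purpose discretization does not know. For hyperbolic *maps*, convergent schemes have been obtained by combining Ulam's projection with smoothing on a larger scale [1] and by frequency truncation [7, 11, 12]; see [2] for validated computations. For *flows*, Froyland, Junge and Koltai [14] proposed to discretize the generator directly, which avoids the integration of trajectories. Their spectral convergence results require a fixed positive amount of noise, and they leave the convergence of their noise-free scheme open. Without noise, convergence of the discrete evolution is known on finite time intervals [19], but this does not imply spectral convergence. Compactification methods such as [27] approximate a different object, the unitary spectrum in $L^2$ of the invariant measure.

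The closest theoretical result is due to Dyatlov and Zworski [10], who showed that the resonances of an Anosov flow are limits of eigenvalues under vanishing viscosity. Discretizing the viscous problem gives an iterated limit, first in the mesh size and then in the viscosity, whose accuracy is in general only of first order in the viscosity. To our knowledge, no mesh-based discretization of the noise-free generator has been proved in the literature to converge to the resonances.

*Stabilization* is the usual remedy when a Galerkin method lacks an inf-sup condition. Continuous interior penalties act on the jumps of the gradient [4, 8]. For maximally smooth splines only the highest normal derivative jumps, which leads to the skeleton penalty of [15]. Its consistency error is of very high order, so it is not evident that it can impose stability in anisotropic norms.

The objective of this work is to show that it does. For every spline degree $k\ge1$ and every positive penalty parameter, we prove convergence of the discrete eigenvalues to all resonances in the single limit $h\to0$. The rate is $h^{2k+1}$ for simple resonances (Proposition 8) and for SRB averages (Corollary 9). The analysis combines two known tools: the escape functions of Faure and Sjöstrand [13], used with dissipation in the spirit of [10], and Thomée's interpretation of spline Galerkin methods as difference schemes [25]. The step that joins them is Lemma 5. It shows that the penalty removes both the grid-scale frequencies and the influence of the boundary, up to errors smaller than any power of $h$, and that it dominates the discretization error on the remaining frequencies.

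Section 2 formulates the problem and the method. Sections 3 and 4 treat stability and error estimates, Section 5 contains the example, and Section 6 concludes. The escape function and the spline estimates are derived in the appendices.

## 2 Spline approximation of the resonance problem

### 2.1 Resonance problem

Let $\Omega\subset\mathbb R^d$ be bounded and open, and let $\varphi_t$ be the flow of a $C^\infty$ vector field $X$. Only the values of $X$ near $\overline\Omega$ matter, so we take $X$ to have compact support.

**Assumption 1 (Hyperbolic attractor).**

1. $\varphi_t(\overline\Omega)\subset\Omega$ for all $t>0$.
2. The set $K:=\bigcap_{t\ge0}\varphi_t(\overline\Omega)$ is hyperbolic. That is, $X\ne0$ on $K$, and over $K$ there is a continuous invariant splitting $\mathbb R^d=\mathbb RX\oplus E_s\oplus E_u$ such that $D\varphi_t|_{E_s}$ and $D\varphi_{-t}|_{E_u}$ decay exponentially and uniformly as $t\to\infty$.

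No regularity of $\partial\Omega$ is required. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mathbb R^d)$. Densities evolve by $\mathcal L_tf:=(f\circ\varphi_{-t})|\det D\varphi_{-t}|$, which solves
$$
\partial_tv+Pv=0,\qquad Pv:=\nabla\cdot(Xv).
$$
For $f\in C_c^\infty(\Omega)$ and $\operatorname{Re}\lambda>0$, set
$$
R(\lambda)f:=\int_0^\infty e^{-\lambda t}\mathcal L_tf\,dt. \tag{1}
$$
As a family of maps into distributions, $R(\lambda)$ continues meromorphically to $\mathbb C$; see [9], or Lemma 4 below. Its poles are the *resonances*, and the *multiplicity* of a resonance is the rank of the residue. At a simple resonance the residue has the form $f\mapsto\ell(f)u_0$, where the distribution $u_0$ is the *resonant state*.

*Remark 1 (Anosov flows).* Embed a closed manifold carrying an Anosov flow in $\mathbb R^d$, and identify a tubular neighborhood with a disc bundle in the normal bundle. Lift the vector field with a metric connection and add a linear contraction of the fibres. The result satisfies Assumption 1. Observables that are constant on the fibres show that every resonance of the Anosov flow is a resonance of the extension.

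### 2.2 Stabilized spline approximation

Fix $k\ge1$ and put $m:=k+1$. Let $B$ be the centered tensor-product B-spline of degree $k$, with Fourier transform
$$
\hat B(\theta)=\prod_{i=1}^d\Big(\frac{\sin(\theta_i/2)}{\theta_i/2}\Big)^m .
$$
For a mesh size $h$ and an arbitrary offset $o\in\mathbb R^d$, let $x_j:=o+hj$ and $B_j(x):=B((x-x_j)/h)$ for $j\in\mathbb Z^d$. The approximation space is
$$
V_h:=\operatorname{span}\{B_j:\operatorname{supp}B_j\subset\overline\Omega\}.
$$
The *skeleton* $\mathcal F_h$ is the set of all faces of the Cartesian knot mesh. For a fixed $\tau>0$ we define
$$
s_h(u,w):=\tau h^{2k}\sum_{F\in\mathcal F_h}\big([\![\partial_n^ku]\!],[\![\partial_n^kw]\!]\big)_F,
$$
$$
A_h(\lambda;u,w):=\lambda(u,w)+(Pu,w)+s_h(u,w),
$$
where $[\![\cdot]\!]$ is the jump across $F$. The discrete problem reads:
$$
\text{Find }\lambda\in\mathbb C,\ 0\ne u\in V_h:\qquad A_h(\lambda;u,w)=0\quad\forall w\in V_h. \tag{2}
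$$
This is a generalized eigenvalue problem with $O(h^{-d})$ unknowns and a bounded number of entries per row. Its eigenvalues are counted with algebraic multiplicity.

We write $D:=-i\nabla$ and
$$
\varepsilon:=\tau h^{2k+1},\qquad \Delta_m:=\sum_{i=1}^dD_i^{2m}.
$$
Constants hidden in $\lesssim$ and $O(\cdot)$ may depend on $X$, $\Omega$, $k$, $\tau$, the smooth data and the compact set of spectral parameters considered. They never depend on $h$ or $o$.

## 3 Stability and well-posedness

We first prove an estimate for $P$ in the presence of high-order dissipation. We then transfer it to (2) through a modified equation.

### 3.1 Anisotropic norms

Let $p(x,\xi):=X(x)\cdot\xi$, let $H_p$ be its Hamilton vector field, and put $\Lambda:=(1+|\xi|^2)^{1/2}$. The following lemma is proved in Appendix A.

**Lemma 2 (Escape function).** *There are an open set $U\supset\overline\Omega$, a constant $c_0>0$ and a real function $G\in C^\infty(\mathbb R^{2d})$ such that $|\partial_x^\alpha\partial_\xi^\beta G|\le C_{\alpha\beta}\Lambda^{-|\beta|}\log(1+\Lambda)$ and*
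$$
H_pG\le-c_0\qquad\text{if }x\in U,\ \ |p|\le c_0|\xi|,\ \ |\xi|\ge1/c_0 .
$$

Fix an arbitrary $b>0$. We work in the half-plane $\operatorname{Re}\lambda>-b$. Choose $\nu$ with
$$
\nu c_0\ge b+2+\sup|\nabla\cdot X|+4m\sup|H_p\log\Lambda|, \tag{3}
$$
and set $G_r:=\nu G+r\log\Lambda$ for $0\le r\le4m$. Choose $N$ such that $\Lambda^{1-N}\lesssim e^{G_r}\lesssim\Lambda^N$ for all these $r$.

We use the Weyl calculus $\operatorname{Op}$ of [16, §§18.5–18.6]; see also [12, Appendix A] for symbols of variable order. We write $S^t$ for the classical symbols $S^t_{1,0}$, and $\Psi^t$ for the operators with symbol in $S^t_{7/8,1/8}$. The functions $e^{\pm G_r}$ are admissible weights for the corresponding metric $\Lambda^{1/4}dx^2+\Lambda^{-7/4}d\xi^2$, and each step of a symbolic expansion gains a factor $\Lambda^{-3/4}$. Hence $W_r:=\operatorname{Op}(e^{G_r})$ has a parametrix $W_r'$ modulo smoothing operators, and for $a\in S^t$,
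$$
W_r\operatorname{Op}(a)W_r'-\operatorname{Op}(a+iH_aG_r)\in\Psi^{t-3/2}. \tag{4}
$$
We define
$$
\|v\|_r^2:=\|W_rv\|^2+\|v\|_{H^{-N}}^2 .
$$
The calculus gives
$$
\|v\|_{H^{1-N}}\lesssim\|v\|_r\lesssim\|v\|_{H^N},\qquad \|\operatorname{Op}(a)v\|_r\lesssim\|v\|_{r+t}\quad(a\in S^t), \tag{5}
$$
where the last constant is bounded by a seminorm of $a$. Let $\mathcal H^r$ be the closure of $C_c^\infty(\Omega)$ in $\|\cdot\|_r$. By (5), $\mathcal H^r$ embeds compactly in $H^{-N}$. We regard $P$ as a closed operator on $\mathcal H^r$ with domain $\{v\in\mathcal H^r:Pv\in\mathcal H^r\}$.

### 3.2 Coercivity

Fix an open set $\Omega'$ with $\overline\Omega\subset\Omega'\Subset U$. From now on, $\Sigma$ denotes a compact subset of $\{\operatorname{Re}\lambda>-b\}$.

**Lemma 3 (Coercivity up to a compact term).** *For each $r\in[0,4m]$ there is a seminorm $|\cdot|_*$ on $S^{2m}$ with the following property. If $\lambda\in\Sigma$, $0\le\varepsilon\le1$, and the symbol of $E$ satisfies $|E|_*\le1$, then*
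$$
\|v\|_r\lesssim\big\|\big(\lambda+P+\varepsilon(\Delta_m+E)\big)v\big\|_r+\|v\|_{H^{-N}}\qquad\forall v\in C_c^\infty(\Omega'), \tag{6}
$$
*uniformly in $\lambda$, $\varepsilon$ and $E$.*

*Proof.* Put $z:=W_rv$ and $\rho:=\|v\|_{H^{-N}}$. Then $v=W_r'z$ up to a term that is $O(\rho)$ in every Sobolev norm. Since $\|z\|_{H^{-2N}}\lesssim\rho$, interpolation gives
$$
\|z\|_{H^{t'}}\le\eta\|z\|_{H^t}+C_\eta\rho\qquad(t'<t,\ \eta>0). \tag{7}
$$
We test with $(1+T)z$, where $T:=\operatorname{Op}(ip\Lambda^{-3/2})$ is skew-adjoint and of order $-1/2$.

The Weyl symbol of $P$ is $ip+\frac12\nabla\cdot X$. By (4), the operator $(1-T)W_r(\lambda+P)W_r'$ has, modulo $\Psi^{-1/4}$, a symbol with real part
$$
q:=\operatorname{Re}\lambda+\tfrac12\nabla\cdot X-H_pG_r+p^2\Lambda^{-3/2}.
$$
Let $\psi(x)\in[0,1]$ be smooth, zero near $\overline{\Omega'}$ and one outside $U$. We claim that the symbol $q+\psi\Lambda^{1/2}\in S^{1/2}$ is at least $2$ for large $|\xi|$.

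- If $x\in U$ and $|p|\le c_0|\xi|$, this follows from Lemma 2 and (3).
- Otherwise $p^2\Lambda^{-3/2}+\psi\Lambda^{1/2}\gtrsim\Lambda^{1/2}$, while the remaining terms are $O(\log\Lambda)$.

The sharp Gårding inequality [16, Theorem 18.1.14] states that a nonnegative symbol in $S^{1/2}$ gives a quadratic form bounded below by $-C\|z\|_{H^{-1/4}}^2$. Moreover, $\operatorname{Op}(\psi\Lambda^{1/2})z$ is $O(\rho)$ in $L^2$, because $\psi$ vanishes near $\overline{\Omega'}$. With (7) we obtain
$$
\operatorname{Re}\big(W_r(\lambda+P)v,(1+T)z\big)\ge\|z\|^2-C\rho^2. \tag{8}
$$

Next, (4) gives $(1-T)W_r\Delta_mW_r'-\Delta_m\in\Psi^{2m-1/2}$. Since $\Delta_m$ is elliptic and nonnegative, (7) yields
$$
\operatorname{Re}\big(W_r\Delta_mv,(1+T)z\big)\ge c\|z\|_{H^m}^2-C\rho^2. \tag{9}
$$
Finally, $W_rEW_r'\in\Psi^{2m}$, with seminorms controlled by those of $E$. We can therefore choose $|\cdot|_*$ such that
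$$
\big|\big(W_rEv,(1+T)z\big)\big|\le c\,|E|_*\big(\|z\|_{H^m}^2+\rho^2\big). \tag{10}
$$
Adding $\varepsilon$ times (9) to (8), using (10), and applying the Cauchy–Schwarz inequality proves (6). ∎

The case $\varepsilon=0$ identifies the resonances with eigenvalues on these spaces.

**Lemma 4 (Fredholm property).** *For $\operatorname{Re}\lambda>-b$, the operator $\lambda+P$ is Fredholm of index zero on $\mathcal H^r$. Its inverse is meromorphic and continues (1). The resonances in this half-plane are the eigenvalues of $-P$, with the same algebraic multiplicities.*

*Proof.* Let $M_\eta$ be a standard mollifier. The operators $M_\eta$ and $[P,M_\eta]$ have symbols bounded in $S^0$ as $\eta\to0$. By (5) and density, $M_\eta v\to v$ and $[P,M_\eta]v\to0$ in $\|\cdot\|_r$ for all $v\in\mathcal H^r$. Thus (6) with $\varepsilon=0$ extends to the domain of $P$. By compactness of the embedding in $H^{-N}$, the operator $\lambda+P$ has closed range and finite-dimensional kernel. Its index is therefore constant on the half-plane [18, §IV.5].

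Now let $\lambda$ be real and large. The norm of $\mathcal L_t$ on $H^{\pm N}$ grows at most exponentially in $t$. An element of the kernel satisfies $\mathcal L_tv=e^{\lambda t}v$, so it vanishes. For $f\in C_c^\infty(\Omega)$, the integral (1) converges in $H^N$. It is supported in a compact subset of $\Omega$ by Assumption 1.1, and it solves $(\lambda+P)v=f$. The range is thus dense, and $\lambda+P$ is bijective.

Analytic Fredholm theory gives the meromorphic inverse. Its residues are the spectral projections of $-P$. Their ranks do not change on restriction to the dense subspace $C_c^\infty(\Omega)$. ∎

### 3.3 Modified equation

Let $\mathcal Y\subset C_c^\infty(\Omega)$ be a fixed finite-dimensional space. We consider $\lambda\in\Sigma$, $f\in\mathcal Y$ and $u=\sum_ju_jB_j\in V_h$ such that
$$
A_h(\lambda;u,w)=(f,w)\qquad\forall w\in V_h. \tag{11}
$$
A quantity is called *negligible* if it is bounded by $C_nh^n(\|u\|+\|f\|)$ for every $n$. For a function, this is required of every Sobolev norm.

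Appendix B supplies two facts.

- By Lemma 11, there is a compact set $K'\subset\Omega$ such that $\sum_{x_j\notin K'}|u_j|$ is negligible.
- By Lemma 10, the scheme acts on the measure $u^\sharp:=h^d\sum_ju_j\delta_{x_j}$ as a difference operator $\mathcal A_h$ with an explicit expansion. Note that $u=\hat B(hD)u^\sharp$.

Choose $\zeta\in C_c^\infty(\Omega)$ equal to one near $K'$. Choose $\chi\in C_c^\infty(\{|\theta|<2\})$ equal to one for $|\theta|\le1$, and write $\chi_t:=\chi(hD/t)$.

**Lemma 5 (Modified equation).** *Let $0<\delta\le1/3$. There are operators $E_h=E_h(\lambda)$ whose symbols are $O(\delta)$ in $S^{2m}$ and $O(h)$ in $S^{2m+1}$, uniformly in $h\le\delta$ and $\lambda\in\Sigma$, with the following property. If $u$ solves (11) and $v:=\zeta\chi_\delta u$, then*

1. *$\big(\lambda+P+\varepsilon(\Delta_m+E_h)\big)v-f$ is negligible;*
2. *$\|u\|\lesssim h^{-N}\|v\|_{H^{-N}}$ up to a negligible term;*
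3. *$(u-v,g)$ is negligible for each $g\in C_c^\infty(\mathbb R^d)$.*

*The constants in 1–3 may depend on $\delta$.*

*Proof.* We use the standard semiclassical calculus for symbols with bounded derivatives [28, Chapter 4], in the left quantization $a(x,hD)$. Remainders of order $h^\infty$ with symbols rapidly decaying in $\theta$ map $u^\sharp$ to negligible functions, because $u^\sharp$ has total variation $\lesssim\|u\|$.

*Step 1: removal of the boundary.* Let $h$ be small. If $B_j\notin V_h$, then $(f,B_j)=0$, and $A_h(\lambda;u,B_j)$ involves only coefficients at nodes outside $K'$. Hence (11) and Lemma 10 give
$$
\mathcal A_hu^\sharp=f^\flat+\varrho,\qquad f^\flat:=\sum_{j\in\mathbb Z^d}(f,B_j)\delta_{x_j}, \tag{12}
$$
where the measure $\varrho$ has negligible total variation. By Poisson summation,
$$
\widehat{f^\flat}(\xi)=\sum_{l\in\mathbb Z^d}e^{2\pi il\cdot o/h}\,\hat B(h\xi+2\pi l)\,\hat f(\xi+2\pi l/h). \tag{13}
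$$

*Step 2: removal of grid-scale frequencies.* Let $\omega\in C_c^\infty(\mathbb R^d\setminus2\pi\mathbb Z^d)$. By Lemma 10, the principal symbol of $h\mathcal A_h$ has a strictly positive real part on $\operatorname{supp}\omega$. The parametrix construction gives a symbol $a'$, supported where $\theta\in\operatorname{supp}\omega$, with
$$
\omega(hD)=a'(x,hD)\,h\mathcal A_h+O(h^\infty).
$$
By (13) and the rapid decay of $\hat f$, the function $a'(x,hD)f^\flat$ is negligible. Together with (12), this shows that
$$
\omega(hD)u^\sharp\ \text{ is negligible}. \tag{14}
$$

*Step 3: the equation at low frequencies.* Put $v_0:=\chi_\delta u$ and $J:=\hat B(hD)^{-1}\chi_{2\delta}$. Then $\chi_\delta u^\sharp=Jv_0$ and $\hat B(hD)Jv_0=v_0$.

The function $J\mathcal A_h(1-\chi_{4\delta})u^\sharp$ is negligible, because the two frequency cutoffs have disjoint supports. The function $J\mathcal A_h(\chi_{4\delta}-\chi_\delta)u^\sharp$ is negligible by (14). By (13), so is $Jf^\flat-f$. Applying $J$ to (12), we conclude that $J\mathcal A_hJv_0-f$ is negligible. By expansion (22) of Lemma 10,
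$$
J\mathcal A_hJv_0=\chi_{2\delta}(\lambda+P+\varepsilon\Delta_m)v_0+\varepsilon E_hv_0,\qquad E_h:=\tau^{-1}h^{-2m}J\,e(x,hD)\,J .
$$
The factor $\chi_{2\delta}$ can be dropped with a negligible error, again by disjointness of supports. This proves statement 1 with $v_0$ in place of $v$.

Since $e$ vanishes to order $2m+1$ at $(\theta,h)=(0,0)$, Taylor's formula gives
$$
h^{-2m}e(x,h\xi,h,\lambda)=h\sum_{|\gamma|\le2m+1}\xi^\gamma e_\gamma(x,h\xi,h,\lambda)
$$
with smooth functions $e_\gamma$. The symbol of $J$ is bounded in $S^0$ uniformly in $h\le\delta$, and $h\Lambda\le5\delta$ on its support. The bounds on $E_h$ follow.

*Step 4: conclusion.* The part of $u$ associated with nodes in $K'$ is supported at a positive distance from $\operatorname{supp}(1-\zeta)$. The rest of $u$ has negligible $L^2$ norm. As the kernel of $\chi_\delta$ decays rapidly on the scale $h$, the difference $v-v_0$ is negligible. This proves statement 1.

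By Parseval's identity and (14), $\|u\|\lesssim\|v_0\|$ up to a negligible term. Moreover $\|v_0\|\lesssim h^{-N}\|v_0\|_{H^{-N}}$, which gives statement 2. Statement 3 follows from $(u-v_0,g)=(u,(1-\overline{\chi}_\delta)g)$. ∎

### 3.4 Well-posedness

To treat neighborhoods of resonances, we allow a finite-rank perturbation
$$
\Theta v:=\sum_i(v,g_i)f_i,\qquad f_i\in C_c^\infty(\Omega),\quad g_i\in C_c^\infty(\mathbb R^d),
$$
which may be zero. Suppose that
$$
\lambda+P+\Theta\ \text{ is injective on }\mathcal H^0\text{ for all }\lambda\in\Sigma. \tag{15}
$$
By Lemma 4, this operator is then invertible on every $\mathcal H^r$. Its inverse $R_\Theta=R_\Theta(\lambda)$ is bounded uniformly on $\Sigma$.

**Proposition 6 (Stability and well-posedness).** *Assume (15), and let $f\in C_c^\infty(\Omega)$. For all sufficiently small $h$ and all $\lambda\in\Sigma$, the problem*
$$
u\in V_h:\qquad A_h(\lambda;u,w)+(\Theta u,w)=(f,w)\quad\forall w\in V_h \tag{16}
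$$
*has a unique solution. For a suitable fixed $\delta$, the function $v=\zeta\chi_\delta u$ satisfies*
$$
\|v\|_{4m}\lesssim\|f\|,\qquad\|u\|\lesssim h^{-N}\|f\|. \tag{17}
$$

*Proof.* Fix $\delta$ so small that $|E_h|_*\le1$ for the seminorm of Lemma 3 with $r=4m$. Put
$$
Z_h:=\lambda+P+\Theta+\varepsilon(\Delta_m+E_h).
$$
We claim that, for small $h$,
$$
\|y\|_{4m}\lesssim\|Z_hy\|_{4m}\qquad\forall y\in C_c^\infty(\Omega),\ \lambda\in\Sigma. \tag{18}
$$
Otherwise there are sequences $h_n\to0$, $\lambda_n\to\lambda$ and $y_n$ with $\|y_n\|_{4m}=1$ and $\|Z_{h_n}y_n\|_{4m}\to0$. A subsequence converges weakly in $\mathcal H^{4m}$ and strongly in $H^{-N}$ to some $y$. Since $\|\Theta y_n\|_{4m}\lesssim\|y_n\|_{H^{-N}}$, estimate (6) shows that $y\ne0$. Passing to the limit in distributions gives $(\lambda+P+\Theta)y=0$, contrary to (15).

A solution of (16) solves (11) with right-hand side $f-\Theta u$, which lies in $\mathcal Y:=\operatorname{span}\{f,f_1,f_2,\dots\}$. By statements 1 and 3 of Lemma 5, $Z_hv-f$ is negligible. Hence (18) and statement 2 give
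$$
\|v\|_{4m}\lesssim\|f\|+h^{N+1}\|u\|,\qquad\|u\|\lesssim h^{-N}\|v\|_{4m}+h(\|u\|+\|f\|).
$$
For small $h$, these imply (17). The same argument with $f=0$ gives uniqueness, and existence follows because $V_h$ is finite dimensional. ∎

## 4 A priori error estimates

### 4.1 Approximation of the resolvent

For $\Theta=0$, the next result concerns the meromorphically continued Laplace transforms of correlation functions.

**Proposition 7 (Error expansion).** *Assume (15), and let $u$ solve (16). For every $g\in C_c^\infty(\mathbb R^d)$, uniformly in $\lambda\in\Sigma$,*
$$
(u,g)=(R_\Theta f,g)-\varepsilon\,(R_\Theta\Delta_mR_\Theta f,g)+O(h^{2k+2}). \tag{19}
$$

*Proof.* By (17), negligible quantities are now $O(h^n)$ for every $n$. Define
$$
y:=f-(\lambda+P+\Theta+\varepsilon\Delta_m)v\in C_c^\infty(\Omega).
$$
By Lemma 5, $y-\varepsilon E_hv$ is negligible. The two bounds on $E_h$, together with (5) and (17), give
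$$
\|y\|_{2m}\lesssim\varepsilon,\qquad\|y\|_0\lesssim\varepsilon h .
$$
The identity $v=R_\Theta(f-\varepsilon\Delta_mv-y)$ first yields $\|v-R_\Theta f\|_{2m}\lesssim\varepsilon$. Inserting this estimate into the same identity, we find
$$
\|v-R_\Theta f+\varepsilon R_\Theta\Delta_mR_\Theta f\|_0\lesssim\varepsilon^2+\varepsilon h\lesssim h^{2k+2}.
$$
Statement 3 of Lemma 5 completes the proof. ∎

### 4.2 Convergence of the spectrum

**Proposition 8 (Spectral convergence).** *Let Assumption 1 hold, and let $k\ge1$ and $\tau>0$.*

1. *A compact subset of $\mathbb C$ without resonances contains no eigenvalue of (2) for sufficiently small $h$.*
2. *Let $\lambda_0$ be a resonance of multiplicity $n$ at which $R$ has a pole of order $\alpha$. Fix a closed disc centered at $\lambda_0$ that contains no other resonance. For small $h$, this disc contains exactly $n$ eigenvalues $\lambda_{h,1},\dots,\lambda_{h,n}$ of (2), and*
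$$
\max_i|\lambda_{h,i}-\lambda_0|\lesssim h^{(2k+1)/\alpha},\qquad\Big|\frac1n\sum_{i=1}^n\lambda_{h,i}-\lambda_0\Big|\lesssim h^{2k+1}.
$$
3. *If $n=1$ and the residue is $f\mapsto\ell(f)u_0$, then*
$$
\lambda_h=\lambda_0-\tau h^{2k+1}\,\ell(\Delta_mu_0)+O(h^{2k+2}). \tag{20}
$$
*A suitably normalized eigenfunction $u_h$ satisfies $|(u_h-u_0,g)|\lesssim h^{2k+1}$ for every $g\in C_c^\infty(\mathbb R^d)$.*

In (20), $\ell$ is extended continuously to $\mathcal H^0$. This is possible by Lemma 4, which also gives $u_0\in\mathcal H^{4m}$.

*Proof.* Choose $b$ so large that the sets in question lie in $\operatorname{Re}\lambda>-b$. Statement 1 is Proposition 6 with $\Theta=0$.

For statement 2, let $n_0$ be the dimension of the kernel of $\lambda_0+P$ in $\mathcal H^0$. By Lemma 4 and density, there are $f_1,\dots,f_{n_0}\in C_c^\infty(\Omega)$ spanning a complement of its range. Choose $g_1,\dots,g_{n_0}$ such that the functionals $(\cdot,g_i)$ are linearly independent on the kernel. Then $\lambda_0+P+\Theta$ is injective, so (15) holds on a small closed disc $\Sigma$ centered at $\lambda_0$. By statement 1, it suffices to consider this disc.

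Let $u^j(\lambda)$ solve (16) with $f=f_j$, and define the holomorphic matrices
$$
\mathbf F_{ij}(\lambda):=\delta_{ij}-(R_\Theta(\lambda)f_j,g_i),\qquad\mathbf F_{h,ij}(\lambda):=\delta_{ij}-(u^j(\lambda),g_i).
$$
By the Weinstein–Aronszajn formula [18, §IV.6], the order of a zero of $\det\mathbf F$ in $\Sigma$ equals the algebraic multiplicity of that point as an eigenvalue of $-P$. Thus the only zero is $\lambda_0$, and it has order $n$. In the same way, the determinant of the matrix of (2) is the product of $\det\mathbf F_h$ and the nonvanishing determinant of the matrix of (16). The zeros of $\det\mathbf F_h$ are therefore the discrete eigenvalues, with multiplicity.

Proposition 7 gives $\mathbf F_h-\mathbf F=O(\varepsilon)$ on $\Sigma$. By Rouché's theorem, $\det\mathbf F_h$ has exactly $n$ zeros there. By the argument principle,
$$
\sum_i\lambda_{h,i}-n\lambda_0=-\frac1{2\pi i}\oint_{\partial\Sigma}\log\frac{\det\mathbf F_h}{\det\mathbf F}\,d\lambda=O(\varepsilon).
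$$
The identity $R=R_\Theta+R_\Theta\Theta R$ shows that $(\mathbf F^{-1})_{ij}=\delta_{ij}+(Rf_j,g_i)$. Hence $|\mathbf F^{-1}|\lesssim|\lambda-\lambda_0|^{-\alpha}$, and $\mathbf F_h$ is invertible unless $|\lambda-\lambda_0|^\alpha\lesssim\varepsilon$. This proves statement 2.

If $n=1$, then $n_0=1$. Put $u_*:=R_\Theta(\lambda_0)f_1$ and $\ell_*(y):=(R_\Theta(\lambda_0)y,g_1)$, so that $\mathbf F'(\lambda_0)=\ell_*(u_*)\ne0$. From
$$
Ry=R_\Theta y+\mathbf F^{-1}(R_\Theta y,g_1)\,R_\Theta f_1
$$
we see that the residue of $R$ is $y\mapsto\ell_*(y)u_*/\ell_*(u_*)$. Since $\lambda_h-\lambda_0=O(\varepsilon)$, expansion (19) gives
$$
0=\mathbf F_h(\lambda_h)=\ell_*(u_*)(\lambda_h-\lambda_0)+\varepsilon\,\ell_*(\Delta_mu_*)+O(h^{2k+2}),
$$
which is (20).

Finally, $\mathbf F_h(\lambda_h)=0$ means that $\Theta u^1(\lambda_h)=f_1$. Thus $u^1(\lambda_h)$ is an eigenfunction of (2). By (19), $(u^1(\lambda_h)-u_*,g)=O(\varepsilon)$, and $u_*$ is a nonzero multiple of $u_0$. ∎

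**Corollary 9 (SRB averages).** *Suppose in addition that the flow on $K$ is topologically transitive, and let $\mu$ be its SRB measure. For small $h$, problem (2) has exactly one eigenvalue in a fixed small neighborhood of zero. Its eigenfunction can be normalized by $\int u_h\,dx=1$, and then*
$$
\Big|\int g\,u_h\,dx-\int g\,d\mu\Big|\lesssim h^{2k+1}\qquad\text{for every }g\in C^\infty(\mathbb R^d).
$$

*Proof.* By the theorem of Bowen and Ruelle [3], the time averages of a continuous function $g$ converge to $\int g\,d\mu$ for Lebesgue-almost every initial point in $\Omega$. Therefore $\lambda R(\lambda)f\to(\int f\,dx)\,\mu$ in distributions as $\lambda\downarrow0$. Hence zero is a simple resonance with resonant state $\mu$. Apply statement 3 of Proposition 8 to cutoffs of $g$ and of the constant function one, and divide. ∎

## 5 An exactly solvable example

In polar coordinates $(r,\vartheta)$ of the plane, consider
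$$
X=\partial_\vartheta-(r-1)\partial_r,\qquad\Omega=\{3/4<r<5/4\}.
$$
Assumption 1 holds, with $K$ the unit circle. For real $g$,
$$
(\mathcal L_tf,g)=\int f(x)\,g(1,\vartheta+t)\,dx+O(e^{-t}).
$$
Expanding $g(1,\cdot)$ in a Fourier series shows that the resonances with $\operatorname{Re}\lambda>-1$ are the points of $i\mathbb Z$, and that they are simple. At $\lambda_0=i$,
$$
\ell(f)=\int fe^{i\vartheta}dx,\qquad(u_0,g)=\frac1{2\pi}\int_0^{2\pi}e^{-i\vartheta}g(1,\vartheta)\,d\vartheta .
$$

Thus $\ell(\Delta_mu_0)$ is the mean of $e^{-i\vartheta}\Delta_me^{i\vartheta}$ over the unit circle. This mean is unchanged if $\Delta_m$ is replaced by its average over rotations, which is $2^{1-2m}\binom{2m}{m}(-\Delta)^m$. Using $-\Delta(r^ae^{i\vartheta})=(1-a^2)r^{a-2}e^{i\vartheta}$, we obtain from (20)
$$
\lambda_h=i-\tau h^{2k+1}\,2^{-2k-1}\binom{2k+2}{k+1}\prod_{j=0}^k(1-4j^2)+O(h^{2k+2}).
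$$
The coefficient is never zero, so the order $2k+1$ is sharp for every $k$ and $\tau$. For $k=1$ we have $\lambda_h=i+\frac94\tau h^3+O(h^4)$. In particular, a discrete eigenvalue may approach a resonance from the right half-plane.

If the penalty is omitted, taking $w=u$ in (2) gives
$$
\operatorname{Re}\lambda\,\|u\|^2=-\tfrac12\int(\nabla\cdot X)|u|^2dx .
$$
Here $\nabla\cdot X=1/r-2\le-2/3$ on $\Omega$. Every eigenvalue of the unstabilized method therefore has real part at least $1/3$, and no resonance is approximated.

## 6 Conclusions

For smooth uniformly hyperbolic attractors, a sparse Galerkin discretization of the noise-free generator recovers all Pollicott–Ruelle resonances, with their multiplicities and without spectral pollution. The method uses no information on the invariant splitting, and any fixed positive weight of the skeleton penalty suffices. Simple resonances converge with the sharp order $2k+1$, and SRB averages converge with at least this order.

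The results have limits. They hold on bounded subsets of the spectral plane, with constants that are not explicit, and they do not give error bounds uniform in time for the discrete evolution. The proof uses the translation invariance of the mesh, so unstructured meshes are not covered. Neither is the particular upwind matrix of [14], whose numerical diffusion is degenerate and not smooth.

## Appendix A. Construction of the escape function

The construction is a variant of that in [13], based on a Lyapunov quadratic form as in [20].

*Proof of Lemma 2.* The flow of $H_p$ is $\Gamma_t(x,\xi)=(\varphi_tx,(D\varphi_t)^{-T}\xi)$, and it preserves $p$. Let $|\Gamma_t|$ denote the length of its covector component.

Over $K$, the set $\{p=0\}$ is the direct sum of the annihilators of $\mathbb RX\oplus E_u$ and $\mathbb RX\oplus E_s$. The first is expanded uniformly in forward time and the second in backward time. Hence there is a time $t_1$ such that $|\Gamma_{t_1}|^2+|\Gamma_{-t_1}|^2\ge4|\xi|^2$ on this set. The quadratic form
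$$
Q_0:=\int_0^{t_1}\big(|\Gamma_t|^2-|\Gamma_{-t}|^2\big)\,dt
$$
satisfies
$$
H_pQ_0=|\Gamma_{t_1}|^2+|\Gamma_{-t_1}|^2-2|\xi|^2\ge2|\xi|^2
$$
there. By compactness, $H_pQ_0>0$ on $\{p=0,\ \xi\ne0\}$ over a neighborhood $U_0$ of $K$.

Choose $t_2$ with $\varphi_{t_2}(\overline\Omega)\subset U_0$, and put $Q:=Q_0\circ\Gamma_{t_2}$. By compactness and homogeneity, there are a bounded open set $U\supset\overline\Omega$ and $c>0$ such that
$$
H_pQ\ge c|\xi|^2\qquad\text{on }\mathcal C:=\{x\in U,\ |p|\le c|\xi|\}.
$$

Let $q:=Q/|\xi|^2$. Since $H_p\log|\xi|^2$ is bounded, there is $\eta>0$ such that $H_pq\ge c/2$ on $\mathcal C\cap\{|q|\le2\eta\}$. Let $F$ be smooth and odd, with $F'>0$ on $(-2\eta,2\eta)$ and $F=1$ on $[2\eta,\infty)$. Let $Y>0$ be smooth, with $Y(q)=|q|$ for $|q|\ge\eta$. Define
$$
L:=\log\big(|\xi|^2Y(q)\big),\qquad G:=-F(q)L .
$$
Then $L=2\log|\xi|+O(1)$, $H_pL=O(1)$, and
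$$
H_pG=-F'(q)(H_pq)L-F(q)H_pL .
$$
On $\mathcal C$, the first term is nonpositive for large $|\xi|$. We distinguish two cases.

- If $|q|\le\eta$, the first term is at most $-c'\log|\xi|$ for some $c'>0$, and it dominates the second.
- If $|q|\ge\eta$, then $L=\log|Q|$. The second term equals $-|F(q)|H_pQ/|Q|$, which is bounded above by a negative constant.

It remains to cut $G$ off near $\xi=0$ and outside a neighborhood of $\overline U$. The symbol bounds follow from homogeneity. ∎

## Appendix B. Spline analysis tools

We use the norm equivalence $\|u\|^2\simeq h^d\sum_j|u_j|^2$. We also use that $\hat B$ vanishes to order $m$ on $2\pi\mathbb Z^d\setminus\{0\}$. As in [24], this implies
$$
\int B\,q\,\psi\,dy=0 \tag{21}
$$
for every polynomial $q$ of degree less than $m$ and every $\mathbb Z^d$-periodic $\psi\in L^2_{\rm loc}$ with mean zero.

Let $M_1(t):=\sum_{l\in\mathbb Z}\big(\sin(t/2)/(t/2+\pi l)\big)^{2m}>0$, and set
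$$
M(\theta):=\prod_iM_1(\theta_i),\qquad\sigma(\theta):=\sum_i\big(2\sin(\theta_i/2)\big)^{2m}\prod_{l\ne i}M_1(\theta_l).
$$
The function $\sigma$ is positive outside $2\pi\mathbb Z^d$, and $\sigma\simeq|\theta|^{2m}$ on $[-\pi,\pi]^d$.

**Lemma 10 (Symbol of the scheme).** *There is a symbol $a(x,\theta,h,\lambda)$, periodic in $\theta$ and with bounded derivatives for $|h|\le1$ and $\lambda\in\Sigma$, such that $\mathcal A_h:=h^{-1}a(x,hD)$ satisfies*
$$
\mathcal A_hu^\sharp=\sum_{j\in\mathbb Z^d}A_h(\lambda;u,B_j)\delta_{x_j}.
$$
*Moreover, $\operatorname{Re}a|_{h=0}=\tau\sigma$, and*
$$
\mathcal A_h=\hat B(hD)(\lambda+P+\varepsilon\Delta_m)\hat B(hD)+h^{-1}e(x,hD), \tag{22}
$$
*where $e(x,\theta,h,\lambda)$ is smooth and vanishes to order $2m+1$ at $(\theta,h)=(0,0)$.*

*Proof.* The mass matrix has symbol $M$. The jumps of the $k$-th derivative of a univariate spline are, up to the factor $h^{-k}$, the $m$-th differences of its coefficients. Hence $s_h$ has symbol $\tau\sigma/h$.

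For the transport term, we integrate by parts in $(PB_{j+n},B_j)$ and sum over $n$. With $\Psi_\theta(y):=\sum_ne^{in\cdot\theta}B(y-n)$, this gives
$$
a=h\lambda M+\tau\sigma+c,\qquad c:=-\int X(x+hy)\cdot\nabla B(y)\,\Psi_\theta(y)\,dy .
$$
Since $B$ is even, $c$ is odd in $(\theta,h)$. Complex conjugation replaces $\theta$ by $-\theta$, so $c$ is purely imaginary at $h=0$.

By Poisson summation, $\Psi_\theta(y)=e^{iy\cdot\theta}(\hat B(\theta)+\psi_\theta(y))$. Here $\psi_\theta$ is Lipschitz and periodic with mean zero, and its Fourier coefficients are $\hat B(\theta+2\pi l)$, $l\ne0$. In particular, $\psi_\theta$ vanishes to order $m$ at $\theta=0$.

The contribution of $\hat B(\theta)$ to $c$ is exactly the symbol of $h\hat B(hD)P\hat B(hD)$, as one checks on plane waves. The remainder is
$$
c_1:=\int B(y)\,\nabla_y\cdot\big(X(x+hy)e^{iy\cdot\theta}\psi_\theta(y)\big)\,dy .
$$
In the Taylor expansion of $X(x+hy)e^{iy\cdot\theta}$ with respect to $(\theta,h)$, the terms of order $n$ are polynomials of degree at most $n$ in $y$. By (21), those with $n<m$ do not contribute to $c_1$. Thus $c_1$ vanishes to order $2m$. Since $c_1$ is odd in $(\theta,h)$, it vanishes to order $2m+1$.

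Finally, $M-\hat B^2=O(|\theta|^{2m})$ and $\sigma-\hat B^2\sum_i\theta_i^{2m}=O(|\theta|^{2m+2})$. Therefore (22) holds with
$$
e:=c_1+h\lambda(M-\hat B^2)+\tau\Big(\sigma-\hat B^2\sum_i\theta_i^{2m}\Big).\qquad∎
$$

The last lemma is a weighted estimate of the type used for stabilized transport methods in [17].

**Lemma 11 (Upstream decay).** *There is a compact set $K'\subset\Omega$, depending only on $X$, $\Omega$ and $\mathcal Y$, such that $\sum_{x_j\notin K'}|u_j|$ is negligible for every solution of (11).*

*Proof.* Let $S\subset\Omega$ be a compact set containing the supports of all elements of $\mathcal Y$. By Assumption 1.1, the set
$$
S':=\varphi_1(\overline\Omega)\cup\bigcup_{0\le t\le1}\varphi_t(S)
$$
is a compact subset of $\Omega$. Choose $0\le\eta\in C_c^\infty(\mathbb R^d)$ vanishing on $S'$ and positive on $\partial\Omega$, and put
$$
\phi:=\int_0^1e^t\,\eta\circ\varphi_t\,dt .
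$$
Then $\phi=0$ on $S$ and $\phi>0$ on $\partial\Omega$. On $\overline\Omega$ we have $X\cdot\nabla\phi=-\eta-\phi\le-\phi$.

Let $\kappa:=h^{-1/(2m)}$, $\phi_j:=\phi(x_j)$, $z_j:=e^{\kappa\phi_j}u_j$ and $z:=\sum_jz_jB_j$. We test (11) with $w:=\sum_je^{2\kappa\phi_j}u_jB_j\in V_h$. The exponents at nodes with overlapping basis functions differ by $O(\kappa h)$, so
$$
|\lambda(u,w)|\lesssim\|z\|^2,\qquad|(f,w)|\lesssim\|f\|\,\|z\| .
$$
The matrix $N_{ij}:=h^{-d}\big((PB_j,B_i)+s_h(B_j,B_i)\big)$ is banded, with entries $O(1/h)$. Within the band,
$$
e^{\kappa(\phi_i-\phi_j)}=1+\kappa\nabla\phi(x_i)\cdot(x_i-x_j)+O(\kappa^2h^2),
$$
and $\kappa^2h\le1$. Writing $z_j=z_i+(z_j-z_i)$ in the linear term, we obtain
$$
\begin{aligned}
(Pu,w)+s_h(u,w)={}&(Pz,z)+s_h(z,z)+\kappa h^d\sum_i|z_i|^2\,\nabla\phi(x_i)\cdot\sum_jN_{ij}(x_i-x_j)\\
&+O\big(\|z\|^2+\kappa\|z\|\,[z]\big),
\end{aligned}
$$
where $[z]^2:=h^d\sum_{|i-j|_\infty\le m}|z_i-z_j|^2$.

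The splines reproduce affine functions, and $s_h$ vanishes on them. Hence $\sum_jN_{ij}(x_i-x_j)=-X(x_i)+O(h)$. Furthermore, $\kappa^2|\theta|^2\le1+h^{-1}|\theta|^{2m}$, so Parseval's identity gives
$$
\kappa^2[z]^2\lesssim\|z\|^2+s_h(z,z).
$$
By Young's inequality, the term $\kappa\|z\|[z]$ can thus be absorbed by $s_h(z,z)$ at the cost of $C\|z\|^2$.

Taking real parts, and using $\operatorname{Re}(Pz,z)\ge-C\|z\|^2$ and $-X\cdot\nabla\phi\ge\phi$, we arrive at
$$
h^d\sum_i(\kappa\phi_i-C_1)|z_i|^2\le\|f\|^2 .
$$
At the nodes with $\kappa\phi_i\le C_1+1$ we have $|z_i|\lesssim|u_i|$. It follows that $\|z\|\lesssim\|u\|+\|f\|$.

Let $c_2:=\frac12\min_{\partial\Omega}\phi$ and $K':=\{x\in\overline\Omega:\phi(x)\le c_2\}$, which is a compact subset of $\Omega$. For $x_j\notin K'$,
$$
|u_j|\lesssim h^{-d/2}e^{-c_2\kappa}(\|u\|+\|f\|).
$$
There are $O(h^{-d})$ nonzero coefficients, and the assertion follows. ∎

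## References

1. M. Blank, G. Keller, C. Liverani, Ruelle–Perron–Frobenius spectrum for Anosov maps. *Nonlinearity* 15 (2002).
2. A. Blumenthal, I. Nisoli, T. Taylor-Crush, A pseudospectral approach to rigorous numerical estimation of resonances of transfer operators. arXiv:2507.09021.
3. R. Bowen, D. Ruelle, The ergodic theory of Axiom A flows. *Invent. Math.* 29 (1975).
4. E. Burman, P. Hansbo, Edge stabilization for Galerkin approximations of convection–diffusion–reaction problems. *Comput. Methods Appl. Mech. Engrg.* 193 (2004).
5. O. Butterley, C. Liverani, Smooth Anosov flows: correlation spectra and stability. *J. Mod. Dyn.* 1 (2007).
6. C. de Boor, *A Practical Guide to Splines*. Springer, 1978.
7. H. Crimmins, G. Froyland, Fourier approximation of the statistical properties of Anosov maps on tori. *Nonlinearity* 33 (2020).
8. J. Douglas, T. Dupont, Interior penalty procedures for elliptic and parabolic Galerkin methods. *Lecture Notes in Physics* 58, Springer, 1976.
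9. S. Dyatlov, C. Guillarmou, Pollicott–Ruelle resonances for open systems. *Ann. Henri Poincaré* 17 (2016).
10. S. Dyatlov, M. Zworski, Stochastic stability of Pollicott–Ruelle resonances. *Nonlinearity* 28 (2015).
11. F. Faure, N. Roy, Ruelle–Pollicott resonances for real analytic hyperbolic maps. *Nonlinearity* 19 (2006).
12. F. Faure, N. Roy, J. Sjöstrand, Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances. arXiv:0802.1780.
13. F. Faure, J. Sjöstrand, Upper bound on the density of Ruelle resonances for Anosov flows. *Comm. Math. Phys.* 308 (2011).
14. G. Froyland, O. Junge, P. Koltai, Estimating long-term behavior of flows without trajectory integration: the infinitesimal generator approach. *SIAM J. Numer. Anal.* 51 (2013).
15. T. Hoang, C. V. Verhoosel, F. Auricchio, E. H. van Brummelen, A. Reali, Skeleton-stabilized isogeometric analysis: high-regularity interior-penalty methods for incompressible viscous flow problems. *Comput. Methods Appl. Mech. Engrg.* 337 (2018).
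16. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*. Springer, 1985.
17. C. Johnson, U. Nävert, J. Pitkäranta, Finite element methods for linear hyperbolic problems. *Comput. Methods Appl. Mech. Engrg.* 45 (1984).
18. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed. Springer, 1976.
19. P. Koltai, Discrete infinitesimal generator of the Frobenius–Perron operator semigroup associated with "outflow systems". arXiv:1103.0530.
20. J. Lewowicz, Lyapunov functions and topological stability. *J. Differential Equations* 38 (1980).
21. I. J. Schoenberg, *Cardinal Spline Interpolation*. SIAM, 1973.
22. M. Pollicott, On the rate of mixing of Axiom A flows. *Invent. Math.* 81 (1985).
23. D. Ruelle, Resonances for Axiom A flows. *J. Differential Geom.* 25 (1987).
24. G. Strang, G. Fix, A Fourier analysis of the finite element variational method. In *Constructive Aspects of Functional Analysis*, C.I.M.E., 1973.
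25. V. Thomée, Spline approximation and difference schemes for the heat equation. In *The Mathematical Foundations of the Finite Element Method*, Academic Press, 1972.
26. S. M. Ulam, *A Collection of Mathematical Problems*. Interscience, 1960.
27. C. Valva, D. Giannakis, Consistent spectral approximation of Koopman operators using resolvent compactification. arXiv:2309.00732.
28. M. Zworski, *Semiclassical Analysis*. American Mathematical Society, 2012.

The elementary properties of B-splines and of the exponential splines $\Psi_\theta$ used in Appendix B can be found in [6, 21].
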